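\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\uo}{{\underline\omega}}
\newcommand{\e}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Id}{\operatorname{Id}}

\title{Physical and SRB measures for random dynamical systems\\ in finite and infinite dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract. {\small We give a necessary and sufficient condition, in terms of the dimension of typical points on transversals, for the sample measures of a random dynamical system to be SRB measures. We show that it is also equivalent to Pesin's entropy formula. The systems are random $C^{1+\alpha}$ maps of a separable Banach space; they need not be injective, and zero Lyapunov exponents are allowed. On compact manifolds, the density assumed by Ledrappier--Young and Blumenthal--Young can be replaced by full dimension, and this is sharp. For the 2D Navier--Stokes equations with the degenerate forcing of Hairer and Mattingly, we obtain the entropy formula, and the SRB property whenever the top exponent is positive.}}

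\vskip .5in
This paper determines when the sample measures of a random dynamical system are SRB measures. The answer makes no reference to a volume on the phase space, and so it applies to stochastic partial differential equations.

\bigskip\noindent
{\bf The picture in finite dimensions}

\smallskip
Compose i.i.d.\ random diffeomorphisms of a compact manifold, and transport a stationary measure $\mu$ from the remote past to the present. The limit is the {\it sample measure}, the random counterpart of a physical measure. Suppose there is a positive Lyapunov exponent. Ledrappier and Young \cite{LY88} proved that if $\mu$ has a density, then the sample measures are SRB, meaning that their conditional measures on unstable manifolds are absolutely continuous. Blumenthal and Young \cite{BY19} gave a geometric proof for continuous densities, in which $\mu$ is decomposed on discs and the discs are pushed forward.

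\bigskip\noindent
{\bf Infinite dimensions}

\smallskip
One of the motivations of \cite{BY19} was to reach dissipative PDEs. Three difficulties arise there. First, there is no Lebesgue measure, and a degenerate noise need not give any natural reference measure for $\mu$. Second, white noise destroys compactness. Third, one has in practice no way to exclude zero exponents. We deal with all three by looking only at finite dimensional submanifolds transverse to the center-stable direction.

\bigskip\noindent
{\bf Main Result (informal version).} {\it For an ergodic random dynamical system on a separable Banach space with a positive Lyapunov exponent, three properties are equivalent: the sample measures are SRB; entropy equals the sum of the positive exponents; typical points have full dimension on a transversal. Quantitatively, the codimension of typical points on any transversal is at least the defect in the entropy formula divided by the top exponent.}

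\bigskip
The precise statement is in Section 1. Its relation to earlier work is as follows.

The theorem of \cite{LY88} was extended to $C^2$ endomorphisms in \cite{LQZ}. For $\R^d$, see \cite{Bi} and the recent paper \cite{LZ}, which also proves a uniqueness theorem. These results are finite dimensional and use a density. On surfaces, Brown and Rodriguez Hertz \cite{BRH} obtain the SRB property from randomness of the stable direction, a hypothesis of a different kind. The fact that full dimension implies the SRB property (Corollary A below) can be read off from the dimension theory of \cite{LY85} for one diffeomorphism, and from that of Brown and Lee \cite{BL} for hyperbolic stationary measures of finitely supported walks. Tsujii \cite{Ts} detected hyperbolic SRB measures of diffeomorphisms through the volume of their regular points.

The equivalence of the SRB property and the entropy formula is due to Ledrappier and Young \cite{LY85} for $C^2$ diffeomorphisms, and to Brown \cite{Br} in class $C^{1+\alpha}$. Zero exponents are handled there through Lipschitz holonomies. Tong \cite{To} has recently found an information-theoretic substitute for these, in work on $C^1$ diffeomorphisms with dominated splittings. Infinite dimensional versions are in \cite{LS,BY17,LuZ}. To our knowledge they all concern injective $C^2$ maps and exclude zero exponents when deducing the SRB property, and neither the entropy formula nor the SRB property was known for the stochastic Navier--Stokes equations. We do not prove that the top exponent of these equations is ever positive.

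Our proof uses neither stable manifolds nor holonomies. The new step is a compactness argument: if the SRB property fails, then typical points are porous on every transversal plane, at a positive proportion of times. That porosity lowers dimension is a classical principle (see \cite{KR}). We also borrow from Ma\~n\'e \cite{M1,M2} a partition, a covering argument and the idea of measuring Bowen balls on transversals. The description of entropy by Bowen balls is Katok's \cite{Ka}, balls with exponentially small radius were introduced by Ben Ovadia and Rodriguez Hertz \cite{BOR}, and pre-balls are from \cite{ABV}.

\section{Setting and statement of results}

Let $(X,\|\cdot\|)$ be a separable real Banach space, and let $P$ be a Borel probability on a Polish space $\Omega$. A {\it random dynamical system} (RDS) is given by a Borel map $(\omega,x)\mapsto f_\omega x$ such that each $f_\omega:X\to X$ is continuously Fr\'echet differentiable. For $\uo=(\omega_n)\in\Omega^\Z$ we write $\uo^+=(\omega_n)_{n>0}$ and $f^n_\uo=f_{\omega_n}\circ\dots\circ f_{\omega_1}$. The shift is $\theta$, and the product laws of $\uo$ and $\uo^+$ are $\P$ and $\P^+$. We fix an ergodic stationary probability $\mu=\int(f_\omega)_*\mu\,dP(\omega)$ and assume throughout:
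\begin{itemize}
\item[(H1)] There are $\alpha\in(0,1]$ and a Borel function $N(\omega,x)\ge1$ with $\log N\in L^1(P\times\mu)$ such that, for a.e.\ $(\omega,x)$, on the closed ball of radius $1/N$ about $x$ the derivative $df_\omega$ has norm at most $N$ and is $\alpha$-H\"older with constant $N$.
\item[(H2)] $\lim\frac1n\log\|df^n_\uo(x)\|_\kappa<0$ a.e., where $\|\cdot\|_\kappa$ is the Kuratowski measure of noncompactness of an operator.
\end{itemize}
Condition (H2) is automatic if the derivatives are compact.

Since the maps need not be injective, we work with orbits. Let $Z=(X\times\Omega)^\Z$, with shift $\tau$. A point $z=(x_n,\omega_n)_{n\in\Z}$ is an {\it orbit} if $x_n=f_{\omega_n}x_{n-1}$ for all $n$. For injective maps an orbit is determined by $(x_0,\uo)$. The following is standard; see \cite{Ar}.

\begin{lem}
There is a unique $\tau$-invariant probability $\mu^*$, carried by orbits, under which $(x_0,\uo^+)$ has law $\mu\times\P^+$. It is ergodic. The conditional law of $x_0$ given $\uo$ is the {\rm sample measure} $\mu_\uo=\lim_n(f^n_{\theta^{-n}\uo})_*\mu$.
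\end{lem}

Let $\lambda_1$ be the top Lyapunov exponent. By (H2) the positive exponents, counted with multiplicity, are finite in number. We write $u$ for their number and $\chi$ for their sum. For a.e.\ $(x,\uo^+)$ the {\it center-stable space}
\[
E^{cs}(x,\uo^+)=\{v\in X:\limsup\tfrac1n\log\|df^n_\uo(x)v\|\le0\}
\]
is closed and has codimension $u$. The {\it unstable manifold} $W^u(z)$ is the set of orbits $z'$ with $\uo'=\uo$ and $\limsup\frac1n\log\|x'_{-n}-x_{-n}\|<0$. For a.e.\ $z$ it is a manifold of dimension $u$. The {\it pathwise entropy} is
\[
h_\mu=\sup_\Pc\ \lim_{n\to\infty}\frac1n\int H_\mu\Big(\bigvee_{k=0}^{n-1}(f^k_\uo)^{-1}\Pc\Big)\,d\P(\uo),
\]
where $\Pc$ runs over the finite Borel partitions of $X$.

A {\it stack} is a measurable partition $\xi$ of a set $K\subset Z$ of positive measure such that, for a.e.\ $z\in K$, the atom $\xi(z)$ lies in $W^u(z)$ and contains all points of $K$ in some $W^u(z)$-neighborhood of $z$. Partitions subordinate to unstable manifolds are examples.

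\begin{defn}
The $\mu_\uo$ are {\bf random SRB measures} if $\lambda_1>0$ and the conditional measures of $\mu^*$ on every stack are absolutely continuous with respect to volume on the unstable manifolds.
\end{defn}

Let $G\subset X\times\Omega^{\Z^+}$, and let $D\subset X$ be an embedded $C^1$ submanifold with $u\le\dim D<\infty$. The part of $G$ seen transversally on $D$ is
\[
G(\uo^+,D)=\{x\in D:\ (x,\uo^+)\in G,\ \ T_xD+E^{cs}(x,\uo^+)=X\}.
\]
We call $G$ {\it full} if it is Borel and $(\mu\times\P^+)(G)=1$. Packing dimension, which is at least Hausdorff dimension, is denoted by $\dim_P$.

\bigskip\noindent
{\bf Main Theorem.} {\it Assume (H1) and (H2). Then $h_\mu\le\chi$. If $\lambda_1>0$, there is a full set $G$ such that
\begin{equation}\label{eq:dim}
\dim_PG(\uo^+,D)\ \le\ \dim D-\frac{\chi-h_\mu}{\lambda_1}\qquad\text{for all $\uo^+$ and all $D$},
\end{equation}
and the following are equivalent.
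\begin{itemize}
\item[(i)] The $\mu_\uo$ are random SRB measures.
\item[(ii)] $h_\mu=\chi$.
\item[(iii)] For every full $G$ there are $\uo^+$ and $D$, with $\dim D=u$, such that $G(\uo^+,D)$ has positive volume in $D$.
\item[(iv)] For every full $G$, \ $\sup_{\uo^+,D}\,\big(\dim_PG(\uo^+,D)-\dim D\big)=0$.
\end{itemize}}

\medskip
The case where $\Omega$ is a point is included. We state three consequences. In the first, $\dim_P\mu$ is the infimum of $\dim_PA$ over sets with $\mu(A)=1$.

\bigskip\noindent
{\bf Corollary A.} {\it Consider i.i.d.\ $C^{1+\alpha}$ maps of a closed $d$-dimensional manifold $M$, with $\int\log^+\|f_\omega\|_{C^{1+\alpha}}dP<\infty$. If $\mu$ is an ergodic stationary measure with $\lambda_1>0$, then
\[
0\le\chi-h_\mu\le\lambda_1\,(d-\dim_P\mu).
\]
In particular, the $\mu_\uo$ are random SRB measures if $\dim_P\mu=d$.}

\bigskip
This contains the main theorem of \cite{BY19}. It is sharp: for the doubling map of the circle and the $(p,1-p)$ Bernoulli measure, the right-hand inequality is an equality. For $p\ne\frac12$ these measures are not SRB, and their dimension tends to $1$ as $p\to\frac12$.

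\bigskip\noindent
{\bf Corollary B.} {\it Assume (H1) and (H2), with $\Omega$ a separable Banach space and $\omega\mapsto f_\omega x$ of class $C^1$ for each $x$. Suppose there are $g_1,g_2,\ldots\in\Omega$ such that
\begin{itemize}
\item[1.] $P$ has absolutely continuous conditional measures on the cosets of the span of any finitely many $g_j$, and
\item[2.] with positive $(P\times\mu)$-probability, the vectors $\partial_\omega f_\omega(x)g_j$ span a dense subspace of $X$.
\end{itemize}
Then $h_\mu=\chi$, and if $\lambda_1>0$ the $\mu_\uo$ are random SRB measures.}

\bigskip
For Gaussian noise, these conditions amount to injectivity of the Malliavin matrix with positive probability. Our main example is the vorticity equation on the two-dimensional torus,
\begin{equation}\label{eq:NS}
dw=(\nu\Delta w-B(w,w))\,dt+\sum_{k\in\mathcal Z}e_k\,dW_k,\qquad B(v,w)=\mathcal Kv\cdot\nabla w .
\end{equation}
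Here $X$ is the space of mean zero $L^2$ functions, $\mathcal K$ is the Biot--Savart operator, $\{e_k\}$ is the real Fourier basis, and the $W_k$ are independent Brownian motions. Suppose that $\mathcal Z\subset\Z^2\setminus\{0\}$ is finite and symmetric, generates $\Z^2$, and contains two vectors of different lengths. Four modes suffice. By \cite{HM06,HM08}, \eqref{eq:NS} then has a unique stationary measure $\mu$, and it is mixing.

\bigskip\noindent
{\bf Corollary C.} {\it For every such $\mathcal Z$ and every $\nu>0$, the time-one maps of \eqref{eq:NS} satisfy $h_\mu=\chi$. If $\lambda_1>0$, the $\mu_\uo$ are random SRB measures.}

\bigskip
The proof counts orbits that start exponentially close together and separate by time $n$. Section 2 states the estimates on this count and deduces the Main Theorem. Section 3 shows that the count grows at a rate strictly below $\chi$ unless the SRB property holds, and Section 4 compares it with entropy. The corollaries are proved in Section 5.

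\bigskip\noindent
{\it Notation.}
\begin{itemize}
\item[--] For an orbit $z$, we write $A_z=df_{\omega_1}(x_0)$, $A^n_z=df^n_\uo(x_0)$ and $N(z)=N(\omega_1,x_0)$. When $z$ is understood, a subscript $k$ means evaluation at $\tau^kz$, as in $A_k$ and $N_k$.
\item[--] Given $\uo^+$, we put $d_n(y,y')=\max_{0\le k\le n}\|f^k_\uo y-f^k_\uo y'\|$. The Bowen ball at $z$ is $B_n(z,r)=\{y:d_n(y,x_0)\le r\}$.
\item[--] $\Hc$ and $\Hc_\infty$ are $u$-dimensional Hausdorff measure and content in $X$, defined using $\sum(\diam)^u$. On a $u$-dimensional plane, both equal the Haar measure that gives mass $1$ to balls of diameter $1$.
\end{itemize}

\section{Preliminaries and Main Proposition}

We assume $u\ge1$ except where the case $u=0$ is mentioned.

\subsection{Charts}

We use the semi-invertible multiplicative ergodic theorem \cite{GQ,Le} in the following tempered form (see also \cite[Section 2]{BD}).

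\begin{prop}[Linear picture]\label{p:lin}
There are $\lambda>0$ and an invariant Borel set $\Gamma$ of orbits, with $\mu^*(\Gamma)=1$, on which $X=E^u_z\oplus E^c_z\oplus E^s_z$. The projections $\pi^u,\pi^c,\pi^s$ are strongly measurable and commute with the cocycle. The spaces $E^u_z,E^c_z$ have constant finite dimensions, $\dim E^u_z=u$, and $E^c_z\oplus E^s_z=E^{cs}(x_0,\uo^+)$. Moreover:
\begin{itemize}
\item[(a)] $A^n_z:E^u_z\to E^u_{\tau^nz}$ is invertible, and it multiplies $\Hc$ by a factor $J_n(z)$ with $\frac1n\log J_n(z)\to\chi$.
\item[(b)] For each $\e>0$ there is a Borel function $C_\e\ge N$ on $\Gamma$, with $C_\e\circ\tau^{\pm1}\le e^\e C_\e$, such that for $n\ge0$
\[
\|A^{-n}_z\pi^u\|,\ \|A^n_z\pi^s\|\le C_\e(z)e^{-\lambda n},\quad
\|A^n_z\pi^{cs}\|\le C_\e(z)e^{\e n},\quad
\|A^n_z\|\le C_\e(z)e^{(\lambda_1+\e)n}.
\]
\end{itemize}
Here $\pi^{cs}=\pi^c+\pi^s$.
\end{prop}

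Put $\beta=\lambda/2$ and $\e_0=\lambda/10$. For $0<\e\le\e_0$, the {\it $\e$-charts} consist of the function $\ell=(2e^\e C_{\alpha\e/2}^2)^{1/\alpha}$ and the norms
\[
|v|_z=2\max\Big\{\sup_{n\ge0}e^{\lambda n}\|A_z^{-n}\pi^uv\|,\ \sup_{n\ge0}e^{-\e n}\|A^n_z\pi^{cs}v\|\Big\}.
\]
Then $\ell\ge N$ and $\ell\circ\tau^{\pm1}\le e^\e\ell$, and Proposition \ref{p:lin}(b) holds with $\ell$ in place of $C_\e$. From the definitions and (H1):
\begin{itemize}
\item[(C1)] $\|v\|\le|v|_z=\max\{|\pi^uv|_z,|\pi^{cs}v|_z\}\le\ell(z)\|v\|$.
\item[(C2)] $|A_zv|_{\tau z}\ge e^\lambda|v|_z$ on $E^u_z$, and $|A_zv|_{\tau z}\le e^\e|v|_z$ on $E^{cs}_z$.
\item[(C3)] If $\ell(z)\|v\|\le1$, then $df_{\omega_1}(x_0+v)-A_z$ has norm at most $(\ell(z)\|v\|)^\alpha$ from $|\cdot|_z$ to $|\cdot|_{\tau z}$.
\end{itemize}
Since $\log\ell\circ\tau-\log\ell$ is bounded, the ergodic theorem and recurrence give $\frac1n\log\ell_n\to0$ a.e.

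\medskip\noindent
{\it Uniformity sets.} An assertion about a compact set $Q\subset\Gamma$ is said to hold {\it on uniformity sets} if it holds for sets $Q$ of measure arbitrarily close to $1$. Our assertions pass to compact subsets, so finitely many can be imposed at once. Using the theorems of Lusin and Egorov, we always choose $Q$ so that $E^u$ is continuous on it, the functions $\ell$ in use are bounded on it, and the sequences
\[
\tfrac1n\log J_n,\qquad \tfrac1n\max_{k\le n}\log\ell_k,\qquad \tfrac1n\textstyle\sum_{k<n}\log N_k
\]
converge uniformly on it. ``For large $n$'' refers to a threshold independent of $z\in Q$ and of $\uo^+$.

\subsection{Cones and graph transforms}

For $0<\delta\le1$ let $\Cc_z(\delta)=\{w:|\pi^{cs}w|_z\le\delta|\pi^uw|_z\}$.

\begin{lem}\label{l:cone}
Given $\e$ and $\delta$, there is $\rho_0\in(0,1)$ with the following property. Let $\|w\|\le\rho_0/\ell(z)$ and $w'=f_{\omega_1}(x_0+w)-x_1$. If $w\in\Cc_z(\delta)$, then $w'\in\Cc_{\tau z}(\delta)$ and $|w'|_{\tau z}\ge e^\beta|w|_z$. If $w\notin\Cc_z(\delta)$, then $|\pi^{cs}w'|_{\tau z}\le e^{2\e}|\pi^{cs}w|_z$.
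\end{lem}

\begin{proof}
By (C3), $|w'-A_zw|_{\tau z}\le\rho_0^\alpha|w|_z$. In the first case $|w|_z=|\pi^uw|_z$, and in the second $|w|_z\le\delta^{-1}|\pi^{cs}w|_z$. Now apply (C2) and take $\rho_0$ small.
\end{proof}

A {\it block} is a compact set $K\subset\Gamma$ of positive measure, on which $\ell\le l$ for some constant $l$, together with $\delta\in(0,1]$ and a bounded linear map $\phi:X\to\R^u$ such that
\begin{equation}\label{eq:block}
\|w\|\le|\phi w|\qquad\text{for all }z\in K,\ w\in\Cc_z(\delta).
\end{equation}
Every set of positive measure contains a block. Indeed, choose a compact subset on which $\ell\le l$ and $E^u_z$ is very close to a fixed $E^u_{z_*}$. For small $\delta$ we have $\|\pi^u_{z_*}w\|\ge\frac12\|w\|$ on these cones, and $\phi$ is $\pi^u_{z_*}$ followed by a suitable isomorphism onto $\R^u$.

\medskip\noindent
{\it Cut-off maps.} Let $z\in\Gamma$ and $y\in X$, put $y_k=f^k_\uo y$, and let $r_k>0$ for $0\le k<n$. Let $p_k$ be the radial retraction onto $\{|v|_k\le r_k\}$; it is $2$-Lipschitz for $|\cdot|_k$. Define
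\[
R_k(v)=f_{\omega_{k+1}}(y_k+p_kv)-y_{k+1}-A_kp_kv,\qquad F_k=A_k+R_k,\qquad F^k=F_{k-1}\circ\dots\circ F_0 .
\]
Then $F_k(0)=0$, and $F_k(v)=f_{\omega_{k+1}}(y_k+v)-y_{k+1}$ when $|v|_k\le r_k$. By (C3), $R_k$ is Lipschitz from $|\cdot|_k$ to $|\cdot|_{k+1}$ with constant
\[
\delta_k=2\big(\ell_k(r_k+\|y_k-x_k\|)\big)^\alpha ,
\]
provided $\delta_k\le2$. For $\Lambda\ge1$, a set $S$ is {\it $\Lambda$-horizontal at $z$} if $|v-v'|_z\le\Lambda|\pi^u(v-v')|_z$ for all $v,v'\in S$.

\begin{lem}\label{l:graph}
There is $\delta_*=\delta_*(\lambda,u)\in(0,1)$ such that the following holds if $\Lambda\sum_{k<n}\delta_k\le\delta_*$ and $S$ is $\Lambda$-horizontal at $z$.
\begin{itemize}
\item[(a)] $F^kS$ is $\Lambda$-horizontal at $\tau^kz$ for $k\le n$. For $k<n$ and $v,v'\in F^kS$,
\[
|\pi^u(F_kv-F_kv')|_{k+1}\ge e^\beta|\pi^u(v-v')|_k .
\]
\item[(b)] $\frac12J_n\Hc(\pi^uS)\le\Hc(\pi^uF^nS)\le2J_n\Hc(\pi^uS)$.
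\item[(c)] If $\pi^uS=E^u_0$, then $\pi^uF^nS=E^u_n$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose $F^kS$ is $\Lambda$-horizontal, and let $U=|\pi^u(v-v')|_k$. The unstable and center-stable components of $F_kv-F_kv'$ have norms at least $(e^\lambda-\delta_*)U$ and at most $(e^\e+\delta_*)\Lambda U$, respectively. This gives (a) if $\delta_*$ is small.

The induced map $\pi^uF^kS\to\pi^uF^{k+1}S$ has the form $A_k\circ(\Id+\psi_k)$, where $\psi_k$ is $\Lambda\delta_k$-Lipschitz for $|\cdot|_k$. The Hausdorff measure of $|\cdot|_k$ on $E^u_k$ is a multiple of $\Hc$. Hence $\Id+\psi_k$ changes $\Hc$ by a factor between $(1-\Lambda\delta_k)^u$ and $(1+\Lambda\delta_k)^u$, and (b) follows. If $\psi_k$ is defined on all of $E^u_k$, then $\Id+\psi_k$ is onto by the contraction principle. This gives (c).
\end{proof}

\subsection{Unstable manifolds}

Let $W_\rho(z)$ be the set of orbits $z'$ with $\uo'=\uo$ and $\|x'_{-k}-x_{-k}\|\le\rho e^{-\beta k}$ for all $k\ge0$. The next statement is the standard consequence of the Hadamard--Perron theorem in the charts above; see \cite{LL,GR}.

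\begin{prop}[Unstable Manifold Theorem]\label{p:unst}
For $z\in\Gamma$, the set $W^u(z)$ is a second countable $C^1$ manifold of dimension $u$, and the $W_\rho(z)$ form a neighborhood base at $z$. The map $z'\mapsto x'_0$ embeds a neighborhood of $z$ onto a $C^1$ disc tangent at $x_0$ to $E^u_z$.
\end{prop}

We use the SRB property only through the following reformulation, which is proved in the Appendix.

\begin{lem}\label{l:crit}
The $\mu_\uo$ fail to be random SRB measures if and only if there is a compact $K\subset\Gamma$ with $\mu^*(K)>0$ such that
\begin{equation}\label{eq:null}
\Hc\{x_0':z'\in K\cap W^u(z)\}=0\qquad\text{for every }z\in K .
\end{equation}
\end{lem}

\subsection{Small Bowen balls}

\begin{lem}\label{l:bowen}
Let $0<a<1$. On uniformity sets the following holds for every $\Lambda\ge1$, all large $n$ and all $z\in Q$. Let $S\subset X$ satisfy
\begin{equation}\label{eq:trans}
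\|v-v'\|\le\Lambda\|\pi^u_z(v-v')\|\qquad\text{for all }v,v'\in S .
\end{equation}
\begin{itemize}
\item[(a)] $B_n(z,e^{-an})$ contains the ball of radius $e^{-(\lambda_1+2a)n}$ about $x_0$.
\item[(b)] $\Hc(S\cap B_n(z,3e^{-an}))\le e^{-\chi n}$.
\item[(c)] If $S$ is a $u$-dimensional affine plane passing within $e^{-2an}$ of $x_0$, then
\[
\Hc(S\cap B_n(z,e^{-an}))\ge e^{-(\chi+3ua)n}.
\]
\end{itemize}
\end{lem}

\begin{proof}
Use $\e$-charts with $\e=\min\{\e_0,\alpha a/10\}$, and let $\ell\le l$ on $Q$. Take the cut-off maps with $y=x_0$ and $r_k=3\ell_ke^{-an}$. They agree with the dynamics on $B_n(z,3e^{-an})$. Since $\ell_k\le le^{\e n}$,
\[
\delta_k\le\bar\delta:=2(3l^2e^{(2\e-a)n})^\alpha,\qquad\text{and}\qquad ne^{2\e n}\bar\delta\to0 .
\]
The set $S-x_0$ is $\Lambda l$-horizontal at $z$, so Lemma \ref{l:graph} applies for large $n$. Write $v_k=F^kv$. If $|v_k|_k\le e^{-an}$ for all $k\le n$, then the cut-off is never active and $x_0+v\in B_n(z,e^{-an})$.

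(a) Let $M=\max_{k\le n}e^{-(\lambda_1+\e)k}|v_k|_k$. The identity $v_k=A^k_zv+\sum_{j<k}A^{k-1-j}_{\tau^{j+1}z}R_j(v_j)$ gives
\[
M\le l^2e^{\e n}\|v\|+nl^2e^{2\e n}\bar\delta M .
\]
So $|v_k|_k\le2l^2e^{(\lambda_1+2\e)n}\|v\|$, which proves (a).

(b) The image of $(S\cap B_n(z,3e^{-an}))-x_0$ under $\pi^uF^n$ lies in a ball of radius $3le^{(\e-a)n}$. By \eqref{eq:trans} and Lemma \ref{l:graph}(b), the measure in question is at most $2\Lambda^uJ_n^{-1}(6le^{(\e-a)n})^u$. This is at most $e^{-\chi n}$ for large $n$.

(c) Let $\zeta\in E^u_n$ with $|\zeta|_n\le e^{-2an}$. By Lemma \ref{l:graph}(c), there is $v\in S-x_0$ with $\pi^uv_n=\zeta$. Put $M=\max_{k\le n}|v_k|_k$. By (C2),
\[
|\pi^uv_k|_k\le e^{-2an}+n\bar\delta M,\qquad |\pi^{cs}v_k|_k\le e^{\e n}(|v|_0+n\bar\delta M).
\]
The hypotheses on $S$ give $|v|_0\le C(e^{-2an}+|\pi^uv|_0)$ with $C=C(l,\Lambda)$. Therefore $M\le C'e^{\e n}(e^{-2an}+n\bar\delta M)$, and so $M\le e^{-an}$ for large $n$. The vectors $\zeta$ fill a set of measure at least $(e^{-2an}/\ell_n)^u$. By Lemma \ref{l:graph}(b), the corresponding points $x_0+v$ fill a set of measure at least $\frac12l^{-u}J_n^{-1}(e^{-2an}/\ell_n)^u$, which proves (c).
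\end{proof}

When $u=0$, the proof of (c) shows that $B_n(z,e^{-an})$ contains the ball of radius $e^{-2an}$ about $x_0$.

\subsection{Main Proposition and proof of Main Theorem}

Write $Q(\uo^+)$ for the set of points $x_0$, as $z$ ranges over the orbits in $Q$ with future noise $\uo^+$. Let $s_n(Q,a)$ be the supremum, over all $\uo^+$, of the cardinalities of sets $\Sigma\subset Q(\uo^+)$ such that
\begin{equation}\label{eq:sep}
\diam\Sigma\le e^{-2an},\qquad d_n(y,y')>2e^{-an}\ \text{ for distinct }y,y'\in\Sigma .
\end{equation}

\begin{prop}[Main Proposition]\label{p:main}
Let $u\ge0$. There is a constant $c\ge0$ such that, for every $a\in(0,1)$, on uniformity sets
\[
s_n(Q,a)\le e^{(\chi-c+4ua)n}\qquad\text{for large }n .
\]
If $u\ge1$ and the $\mu_\uo$ are not random SRB measures, one can take $c>0$.
\end{prop}

\begin{prop}\label{p:ent}
\begin{itemize}
\item[(a)] For $u\ge0$ and $c$ as above, $h_\mu\le\chi-c$.
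\item[(b)] For $u\ge1$ there is a constant $C_*$ such that, for every small $a>0$, on uniformity sets $s_n(Q,a)\le e^{(h_\mu+C_*a)n}$ for large $n$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Main Theorem assuming Propositions \ref{p:main} and \ref{p:ent}]
Proposition \ref{p:ent}(a) gives $h_\mu\le\chi$, and also (ii)$\Rightarrow$(i).

{\it Proof of \eqref{eq:dim}.} For each $a$ in a sequence tending to $0$, choose countably many compact sets $Q$ that cover almost all of $Z$ and satisfy Lemma \ref{l:bowen} and Proposition \ref{p:ent}(b). Let $G_a$ be the union of their projections to $X\times\Omega^{\Z^+}$, and let $G=\bigcap_aG_a$. This is a full set.

Fix $a$, $\uo^+$ and $D$, and let $d=\dim D$. We claim that $G(\uo^+,D)$ is a countable union of sets $Y$ of the following kind.
\begin{itemize}
\item[--] $Y\subset Q(\uo^+)$ for one of our sets $Q$. For $x\in Y$, fix an orbit $z(x)\in Q$ with present position $x$ and future noise $\uo^+$.
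\item[--] There is a bi-Lipschitz $C^1$ parametrization $\psi$ of a piece of $D$ by a cube $I^u\times I^{d-u}$, such that $\psi^{-1}Y$ lies in the concentric cube of half the size.
\item[--] There is $\Lambda$ such that every slice $\psi(I^u\times\{t\})$ satisfies \eqref{eq:trans} at $z(x)$, for every $x\in Y$.
\end{itemize}
To see this, take a countable atlas of $D$. At a point $x=\psi(p)$ of $G(\uo^+,D)$, the map $\pi^u_{z(x)}d\psi_p$ has rank $u$, so it is injective on some coordinate $u$-plane. By continuity of $d\psi$, \eqref{eq:trans} holds with an integer $\Lambda$ on the parallel slices of a small rational cube around $p$. There are only countably many choices.

Split $Y$ into $Ce^{2adn}$ sets of diameter at most $e^{-2an}$, and take in each a maximal subset satisfying \eqref{eq:sep}. By Proposition \ref{p:ent}(b), $Y$ is covered by $Ce^{(h_\mu+(C_*+2d)a)n}$ balls $B_n(z(x),2e^{-an})$ with $x\in Y$. By Lemma \ref{l:bowen}(a), the same balls with radius $3e^{-an}$ cover the $e^{-(\lambda_1+2a)n}$-neighborhood of $Y$. By Lemma \ref{l:bowen}(b) and Fubini's theorem, the preimage of this neighborhood under $\psi$ has volume at most $Ce^{-(\chi-h_\mu-(C_*+2d)a)n}$. So the upper box dimension of $Y$ is at most
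\[
d-\frac{\chi-h_\mu-(C_*+2d)a}{\lambda_1+2a}.
\]
The same bound then holds for $\dim_PG(\uo^+,D)$. Letting $a\to0$ proves \eqref{eq:dim}.

{\it The remaining implications.} Clearly (iii)$\Rightarrow$(iv), and \eqref{eq:dim} gives (iv)$\Rightarrow$(ii). Assume (i), and let $G$ be full. Choose a compact $K\subset\Gamma$ of positive measure on which $(x_0,\uo^+)\in G$. By Lemma \ref{l:crit}, \eqref{eq:null} fails for some $z\in K$. By Proposition \ref{p:unst}, countably many open sets embedded by $z'\mapsto x_0'$ cover $K\cap W^u(z)$. One of the image discs $D$ therefore contains a positive volume of points $x'_0$ with $z'\in K\cap W^u(z)$ and $T_{x'_0}D=E^u_{z'}$. These points belong to $G(\uo^+,D)$, so (iii) holds.
\end{proof}

\section{Proof of the Main Proposition}

In this section $\ell$ and $|\cdot|_z$ refer to the $\e_0$-charts. If $u=0$, the remark after Lemma \ref{l:bowen} gives $s_n(Q,a)\le1$ for large $n$. So we assume $u\ge1$.

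\subsection{Reduction to a volume estimate}

Fix $a$ and a set $Q$ satisfying Lemma \ref{l:bowen}, with $\ell\le l'$ on $Q$. Since $E^u$ is continuous on $Q$, we can split $Q$ into finitely many pieces, each having a $u$-dimensional subspace $E$ that is $1$-horizontal at all of its points. Such an $E$ satisfies \eqref{eq:trans} with $\Lambda=l'$.

Let $\Sigma$ satisfy \eqref{eq:sep}, and represent each of its points by an orbit in $Q$ with the given $\uo^+$. Up to a bounded factor in $\#\Sigma$, we may assume that these orbits lie in one piece. Let $D$ be the plane parallel to $E$ through a point of $\Sigma$, and put
\[
Y=D\cap\bigcup_zB_n(z,e^{-an}),
\]
the union being over the chosen orbits. These Bowen balls are disjoint, so Lemma \ref{l:bowen}(c) gives
\[
\#\Sigma\le e^{(\chi+3ua)n}\,\Hc(Y).
\]
For large $n$ we have $\diam Y\le1$, so $\Hc(Y)\le1$. This proves Proposition \ref{p:main} with $c=0$.

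Assume from now on that the $\mu_\uo$ are not SRB. It remains to find $c>0$, independent of $a$ and $Q$, such that
\begin{equation}\label{eq:goal}
\Hc(Y)\le e^{-cn}\qquad\text{for large }n .
\end{equation}

\subsection{Porosity}

Fix $K$ as in Lemma \ref{l:crit}. After shrinking it, we have $\ell\le l$ on $K$. For $z\in K$, an integer $L\ge1$ and $\sigma>0$, let $\Xi(z,L,\sigma)$ be the set of points of $X$ within distance $\sigma$ of $x'_0$, for some $z'\in K$ satisfying
\[
\omega'_k=\omega_k\quad(k\ge-L),\qquad \|x'_{-k}-x_{-k}\|\le e^{-\beta k}+\sigma\quad(0\le k\le L).
\]

\begin{lem}\label{l:por}
For every $\eta>0$ there are $L$ and $\sigma$ such that $\Hc_\infty(\Xi(z,L,\sigma))<\eta$ for all $z\in K$.
\end{lem}

\begin{proof}
Otherwise there are $z_j\to z$ in $K$ with $\Hc_\infty(\Xi(z_j,j,1/j))\ge\eta$. By \eqref{eq:null}, the set $\{x'_0:z'\in K\cap W_1(z)\}$ lies in an open set $U$ with $\Hc_\infty(U)<\eta$. Choose $y_j\in\Xi(z_j,j,1/j)\setminus U$, and let $z'_j\in K$ be a corresponding orbit. Along a subsequence, $z'_j\to z'\in K$. Then $z'\in W_1(z)$, so $y_j\to x'_0\in U$. This is a contradiction.
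\end{proof}

\noindent{\it Choice of constants.} The constants are fixed in the following order, and none depends on $a$ or $Q$. First choose $\rho\in(0,\frac12)$ with
\begin{equation}\label{eq:rho}
\sum_{j\ge1}2\big(3\rho l^2e^{-(\beta-2\e_0)j}\big)^\alpha\le\delta_*/2 .
\end{equation}
Put $C_0=4(l^2/\rho)^u$ and $\gamma=\mu^*(K)/2$, and choose $\eta$ with $(C_0\eta)^\gamma=e^{-2}$. Take $L$ and $\sigma$ from Lemma \ref{l:por}. Increasing $L$ only shrinks $\Xi$, so we may assume $e^{-\beta L}\le\sigma/2$. We shall prove \eqref{eq:goal} with $c=1/L$.

By the ergodic theorem, we may require of $Q$ that, for large $n$, each $z\in Q$ has at least $\gamma n$ times $t\in(L,n]$ with $\tau^tz\in K$.

\subsection{Loss of volume at each visit}

For $y\in Y$, let $z(y)$ be the orbit whose Bowen ball contains $y$. For a set of times $T\subset(L,n]$ contained in one residue class mod $L$, let
\[
Y_T=\{y\in Y:\tau^tz(y)\in K\text{ for all }t\in T\}.
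\]
There are at most $L2^{n/L+1}$ such sets $T$, and the $Y_T$ with $\#T\ge\gamma n/L$ cover $Y$. Fix one of them.

Write $w_k=f^k_\uo w$ for $w\in D$, and define metrics on $D$ by
\[
\hat d_t(w,y)=\max_{0\le k\le t}e^{\beta(t-k)}\|w_k-y_k\| .
\]
Let $V_t(y,r)\subset D$ denote the open balls of $\hat d_t$, and put $U_t=\bigcup_{y\in Y_T}V_t(y,\rho)$. Both lemmas below are for large $n$.

\begin{lem}\label{l:pre}
Let $y\in Y_T$, $t\in T$ and $S\subset V_t(y,3\rho)$. If $\Hc_\infty(f^t_\uo S)\le\eta$, then $\Hc(S)\le C_0\eta\,\Hc(V_t(y,\rho))$.
\end{lem}

\begin{proof}
Use the cut-off maps along $z(y)$, centered at the points $y_k$, with $r_k=3\rho le^{-(\beta-\e_0)(t-k)}$. Since $\tau^tz(y)\in K$, we have $\ell_k\le le^{\e_0(t-k)}$. So the cut-off maps agree with the dynamics on $V_t(y,3\rho)$ up to time $t$. By \eqref{eq:rho},
\[
\sum_{k<t}\delta_k\le\frac{\delta_*}2+2\sum_{k<t}(\ell_ke^{-an})^\alpha\le\delta_* ,
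\]
because $\frac1n\max_{k\le n}\log\ell_k\to0$ uniformly on $Q$. Thus Lemma \ref{l:graph} applies with $\Lambda=1$ to subsets of $E=D-y$.

At time $t$ we have $\|\pi^u\|\le l$, so $\Hc(\pi^uF^t(S-y))\le l^u\eta$. Hence
\[
\Hc(\pi^u(S-y))\le2J_t^{-1}l^u\eta .
\]
Next, each $\zeta\in E^u_t$ with $|\zeta|_t<\rho$ equals $\pi^uF^tv$ for some $v\in E$. By Lemma \ref{l:graph}(a), applied to $v$ and $0$, we have $|F^kv|_k<\rho e^{-\beta(t-k)}\le r_k$ for $k\le t$. So $y+v\in V_t(y,\rho)$, and therefore
\[
\Hc\big(\pi^u(V_t(y,\rho)-y)\big)\ge\tfrac12J_t^{-1}(\rho/l)^u .
\]
Finally, $\pi^u:E\to E^u_0$ is a linear isomorphism, so it preserves ratios of volumes.
\end{proof}

\begin{lem}\label{l:loss}
If $t<t'$ belong to $T$, then $\Hc(U_{t'})\le C_0\eta\,\Hc(U_t)$.
\end{lem}

\begin{proof}
Let $\{y^i\}$ be a maximal subset of $Y_T$ whose mutual $\hat d_t$-distances are at least $2\rho$. The balls $V_t(y^i,\rho)$ are disjoint subsets of $U_t$.

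Let $w\in U_{t'}$, say $\hat d_{t'}(w,y)<\rho$ with $y\in Y_T$. Since $t'-t\ge L$, we have $\hat d_t(w,y)<\rho e^{-\beta L}$. Choose $i$ with $\hat d_t(y,y^i)<2\rho$. Then $w\in V_t(y^i,3\rho)$.

Now compare the orbits $\tau^tz(y)$ and $\tau^tz(y^i)$. Both lie in $K$. Their noises agree at times $\ge-L$, because $t>L$. For $0\le k\le L$, their positions at time $-k$ differ by at most
\[
2\rho e^{-\beta k}+2e^{-an}\le e^{-\beta k}+\sigma .
\]
Also, $w_t$ is within $\rho e^{-\beta L}+e^{-an}\le\sigma$ of the present position of $\tau^tz(y)$. Hence $w_t\in\Xi(\tau^tz(y^i),L,\sigma)$.

By Lemmas \ref{l:por} and \ref{l:pre}, the points $w$ assigned to a given $i$ have measure at most $C_0\eta\,\Hc(V_t(y^i,\rho))$. Sum over $i$.
\end{proof}

Each $U_t$ contains $Y_T$ and has diameter at most $2$. Applying Lemma \ref{l:loss} to consecutive elements of $T$ gives $\Hc(Y_T)\le2^u(C_0\eta)^{\#T-1}$. Therefore
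\[
\Hc(Y)\le L2^{n/L+1}\cdot2^u(C_0\eta)^{-1}e^{-2n/L}\le e^{-n/L}
\]
for large $n$. This is \eqref{eq:goal}, and Proposition \ref{p:main} is proved. \qed

\section{Entropy and small Bowen balls}

This section proves Proposition \ref{p:ent}.

\subsection{Upper bound for entropy}

Here $u\ge0$. The count $s_n$ concerns sets of diameter $e^{-2an}$, and in infinite dimensions a compact set may require too many of these. The next lemma shows that a short initial run of the dynamics cures this.

\begin{lem}\label{l:fin}
There is a constant $C_1$ such that on uniformity sets, for large $n$ and every $\uo^+$, the set $f^n_\uo Q(\uo^+)$ is covered by $e^{C_1n}$ sets of diameter at most $e^{-\beta n}$.
\end{lem}

\begin{proof}
Use $\e$-charts with $\e=\min\{\e_0,\alpha\beta/2\}$, and let $\ell\le l$ on $Q$. Put $p=\dim(E^u\oplus E^c)$ and $\rho_k=\rho e^{-\beta k}$, where $\rho\le1/l$ is small. We construct increasing finite partitions $\Yc_k$ of the set of orbits in $Q$ with future noise $\uo^+$. They will have the property that two orbits in one element of $\Yc_k$ are $\rho_j$-close at time $j$, for $0\le j\le k$.

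Let $\Yc_0$ consist of at most $M$ sets, on each of which $x_0$ varies by at most $\rho^2$. By compactness of $Q$, $M$ can be taken independent of $\uo^+$.

Given an element of $\Yc_k$, choose $z$ in it such that $N_k(z)$ is at most twice the infimum of $N_k$ on that element. For $z'$ in the same element, put $w_j=x'_j-x_j$. Since $\rho_j\le1/\ell_j$, (H1) gives $\|w_{j+1}-A_jw_j\|\le\ell_j\rho_j^{1+\alpha}$ for $j\le k$. Hence
\[
\|\pi^sw_{k+1}\|\le le^{-\lambda(k+1)}\rho^2+\sum_{j\le k}\ell_{j+1}e^{-\lambda(k-j)}\ell_j\rho_j^{1+\alpha}\le C(l)\rho^\alpha\rho_{k+1}\le\tfrac14\rho_{k+1}
\]
if $\rho$ is small. So $w_{k+1}$ lies within $\frac14\rho_{k+1}$ of a fixed $p$-dimensional subspace, and $\|w_{k+1}\|\le N_k(z)\rho_k$. We can therefore split the element into at most $(CN_k(z))^p$ sets on which $x'_{k+1}$ varies by at most $\rho_{k+1}$, with $C=C(\beta)$. This defines $\Yc_{k+1}$.

To count, give each element of $\Yc_0$ weight $1$, and at each step divide the weight of an element equally among its parts. The element of $\Yc_n$ containing $z'$ has weight at least $\prod_{k<n}(2CN_k(z'))^{-p}$, and the total weight is at most $M$. Since $\frac1n\sum_{k<n}\log N_k\to\int\log N$ uniformly on $Q$, the lemma follows.
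\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ent}(a)]
Let $\Pc=\{P_1,\dots,P_q\}$ be a Borel partition of $X$, and let $\eta>0$. Choose compact sets $P'_i\subset P_i$ with $\mu(\bigcup P'_i)>1-\eta$. Let $\Pc'$ be the partition into $\bigcup P'_i$ and the sets $P_i\setminus P'_i$. Then $H_\mu(\Pc')\to0$ as $\eta\to0$.

Fix $a$, and choose $Q$ with $\mu^*(Q)>1-\eta$ satisfying Proposition \ref{p:main} and Lemma \ref{l:fin}. Put $n_1=\lceil2an/\beta\rceil$ and $Q_n=Q\cap\tau^{-n_1}Q$. Apply Lemma \ref{l:fin} up to time $n_1$, and then take a maximal set satisfying \eqref{eq:sep} in each of the resulting pieces. We find that $Q_n(\uo^+)$ is covered by at most
\[
M_n=e^{C_1n_1+(\chi-c+4ua)n}
\]
closed sets, on each of which $f^k_\uo$ varies by at most $4e^{-an}$ for $n_1\le k\le n_1+n$.

For large $n$, this variation is smaller than the distances between the $P'_i$. On each of these sets, the $\Pc'$-itinerary during those times then determines the $\Pc$-itinerary. Hence
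\begin{align*}
H_\mu\Big(\bigvee_{k<n_1+n}(f^k_\uo)^{-1}\Pc\Big)\le{}&n_1\log q+\log(M_n+1)+\mu\big(X\setminus Q_n(\uo^+)\big)\,n\log q\\
&+\sum_{n_1\le k<n_1+n}H_\mu\big((f^k_\uo)^{-1}\Pc'\big).
\end{align*}
Integrate over $\uo^+$. The third term contributes at most $2\eta n\log q$. By concavity and stationarity, the last contributes at most $nH_\mu(\Pc')$. Divide by $n$, let $n\to\infty$, and then let $a,\eta\to0$.
\end{proof}

\subsection{Lower bound for entropy}

\begin{proof}[Proof of Proposition \ref{p:ent}(b)]
Let $a<\min\{1,\beta\}/2$, and use $\e$-charts with $\e=a/10$. Fix a block $(K,l,\delta,\phi)$, and let $\rho_0$ be as in Lemma \ref{l:cone}.

\medskip\noindent
{\it A partition.} For $z\in K$, let $r(z)$ be the first return time to $K$, and put
\[
b(z)=\Big\lceil\sum_{k<r(z)}(\e+\log N_k)\Big\rceil .
\]
By Kac's formula, $b$ is integrable on $K$. Define a partition $\Ac$ of $Z$ as follows. One element is $Z\setminus K$. On $K$, we record $b(z)$ and the cube containing $\phi x_0$ in a grid of cubes of diameter $\rho_0l^{-1}e^{-b(z)}$. For a given value of $b$ only $Ce^{ub}$ cubes occur, so $H(\Ac)<\infty$.

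Write $\Ac_i^j=\bigvee_{k=i}^j\tau^{-k}\Ac$. By the chain rule, the information of $\Ac_0^n$ given $\uo^+$ is $\sum_{k\le n}I_k\circ\tau^k$, where $I_k$ is the information of $\Ac$ given $\Ac_{-k}^{-1}$ and $(\omega_j)_{j>-k}$. These conditioning $\sigma$-algebras increase with $k$. So Breiman's proof of the Shannon--McMillan--Breiman theorem applies and gives
\[
-\tfrac1n\log\mu^*\big(\Ac_0^n(z)\,|\,\uo^+\big)\to H\big(\Ac\,|\,\Ac_{-\infty}^{-1},\uo\big)\qquad\text{a.e.}
\]
The limit is the entropy of $\Ac$ relative to the noise. It is at most $h_\mu$ by the relative Kolmogorov--Sinai theorem \cite{Bo}, since the $x_n$ and $\uo$ generate the Borel sets of $Z$. We choose $Q$ so that this convergence is uniform on it, as is that of the Birkhoff averages of $1_K$.

Put $n'=n+\lceil an/\beta\rceil\le2n$. For large $n$ we then have:
\begin{itemize}
\item[(1)] For each $\uo^+$, the orbits in $Q$ with this future noise meet at most $e^{(h_\mu+a)n'}$ elements of $\Ac_0^{n'}$.
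\item[(2)] For $z\in Q$, we have $\ell_k\le e^{\e n}$ for $0\le k\le n'$. Also $\prod_{j\le i<k}N_i\le e^{\e n}$ whenever $0\le j\le k\le n'$ and the orbit does not visit $K$ strictly between times $j$ and $k$.
\end{itemize}
The last bound holds because such time intervals have length $o(n)$, so the sum of $\log N_i$ over them is $o(n)$.

By (1), it suffices to prove the following claim; one can then take $C_*=2+(\chi+1)/\beta$.

\medskip\noindent
{\it Claim. If $z,z'\in Q$ have the same $\uo^+$, lie in the same element of $\Ac_0^{n'}$, and satisfy $\|x'_0-x_0\|\le e^{-2an}$, then $d_n(x_0,x'_0)\le e^{-an}$.}

\medskip
Put $w_k=x'_k-x_k$. Let $k_*$ be the first $k\ge0$ with $w_k\in\Cc_{\tau^kz}(\delta)$, possibly $k_*=\infty$. We show by induction that $\|w_k\|\le\rho_0/\ell_k$ for $k\le n'$. As long as this holds, Lemma \ref{l:cone} applies and $\|w_{k+1}\|\le N_k\|w_k\|$. There are three stages.
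\begin{itemize}
\item[--] For $k<k_*$, Lemma \ref{l:cone} gives $\|w_k\|\le\delta^{-1}e^{2\e k}|w_0|_0\le e^{(5\e-2a)n}$.
\item[--] From $k_*$ up to the first visit to $K$ at a time $\ge k_*$, (2) gives $\|w_k\|\le e^{(6\e-2a)n}$. This bound and the previous one are smaller than $\rho_0/\ell_k$.
\item[--] From time $k_*$ on, $w_k$ stays in the cone. At a visit to $K$ at time $j\ge k_*$, \eqref{eq:block} and the definition of $\Ac$ give $\|w_j\|\le\rho_0l^{-1}e^{-b(\tau^jz)}$. So with $r=r(\tau^jz)$, we have $\|w_k\|\le\rho_0l^{-1}e^{-\e r}\le\rho_0/\ell_k$ for $j\le k\le j+r$.
\end{itemize}
This completes the induction. Now let $k\le n$. If $k<k_*$, the first stage gives $\|w_k\|\le e^{-an}$. Otherwise, expansion in the cone gives
\[
\|w_k\|\le e^{-\beta(n'-k)}|w_{n'}|_{n'}\le\rho_0e^{-\beta(n'-n)}\le e^{-an}. \qedhere
\]
\end{proof}

\section{Proofs of the corollaries}

\subsection{Compact manifolds}

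\begin{proof}[Proof of Corollary A]
Embed $M$ smoothly in a Euclidean space $X$. Let $\Pi$ be the retraction of a tubular neighborhood onto $M$, and let $\varphi$ be a smooth cut-off function supported in that neighborhood and equal to $1$ near $M$. The maps $\varphi\cdot(f_\omega\circ\Pi)$ of $X$ satisfy (H1) and (H2). They have the same entropy, positive exponents and unstable manifolds as the $f_\omega$.

Their derivatives vanish on the normal spaces of $M$, so $T_xM+E^{cs}(x,\uo^+)=X$ for $x\in M$. Let $G$ be as in \eqref{eq:dim}. By Fubini's theorem, $\mu(G(\uo^+,M))=1$ for some $\uo^+$. Now apply \eqref{eq:dim} with $D=M$, and use (ii)$\Rightarrow$(i).
\end{proof}

\subsection{Noise with dense range}

\begin{proof}[Proof of Corollary B]
If $\lambda_1\le0$, then $h_\mu\le\chi=0$. Otherwise we verify (iii). Let $G$ be full, and let $(x,\omega,\uo^+)$ have law $\mu\times P\times\P^+$. By stationarity, almost surely $(f_\omega x,\uo^+)\in G$ and $E^{cs}(f_\omega x,\uo^+)$ is closed of codimension $u$.

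A dense subspace of $X$ projects onto the finite dimensional quotient $X/E^{cs}$. There are only countably many ways to choose $u$ of the $g_j$. Hence for one choice, with span $H$, the event
\[
(f_\omega x,\uo^+)\in G,\qquad \partial_\omega f_\omega(x)H\oplus E^{cs}(f_\omega x,\uo^+)=X
\]
has positive probability. By hypothesis 1 and Fubini's theorem, there are $x$, $\uo^+$ and $\omega_*$ such that this event occurs at $\omega=\omega_*+g$ for a set of $g\in H$ of positive Lebesgue measure. Near a density point belonging to this set, $g\mapsto f_{\omega_*+g}x$ is a $C^1$ embedding. Its image $D$ satisfies (iii).
\end{proof}

\subsection{The Navier--Stokes equations}

\begin{proof}[Proof of Corollary C]
Let $\Omega=C_0([0,1],\R^{\mathcal Z})$ with Wiener measure $P$, and let $f_\omega$ be the time-one map of \eqref{eq:NS}. It is standard that $f_\omega x$ is defined for all $(\omega,x)$, is smooth in $(\omega,x)$, and has compact derivative in $x$; see \cite{KS}. In particular (H2) holds. Since $\mu$ is mixing, it is ergodic for the time-one chain.

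\medskip\noindent
{\it Verification of (H1).} Let $\|\cdot\|_s$ be the $H^s$ norm, and for a solution $w$ put $I(w)=\int_0^1\|w\|_1^2dt$. By the enstrophy balance, $I$ is integrable for $P\times\mu$. We have $\|\mathcal Kv\|_{L^\infty}\le C\|v\|_1$, and so
\[
\langle B(w',v),v\rangle=0,\quad|\langle B(v,w),v\rangle|\le C\|v\|_1\|w\|_1\|v\|,\quad\|B(v,v')\|_{-1}\le C\|v\|_1\|v'\| .
\]
Let $w,w'$ be solutions of \eqref{eq:NS}, and suppose $\partial_tv=\nu\Delta v-B(w',v)-B(v,w)+g$. The energy inequality and Gronwall's lemma give
\begin{equation}\label{eq:energy}
\sup_{t\le1}\|v\|^2+\int_0^1\|v\|_1^2dt\le Ce^{CI(w)}\Big(\|v(0)\|^2+\int_0^1\|g\|_{-1}^2dt\Big).
\end{equation}
We use this three times.
\begin{itemize}
\item[--] The difference $v=w'-w$ of two solutions with the same noise solves this equation with $g=0$. So $\|w'(0)-w(0)\|\le e^{-CI(w)}$ implies $I(w')\le2I(w)+2C$.
\item[--] First variations along $w'$ solve it with $w$ replaced by $w'$ and $g=0$.
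\item[--] The second variation along $w'$, associated with first variations $v_1,v_2$, solves the latter equation with $v(0)=0$ and $g=-B(v_1,v_2)-B(v_2,v_1)$.
\end{itemize}
So $df_\omega$ and $d^2f_\omega$ are bounded by $e^{C'(1+I(w))}$ on the ball of radius $e^{-CI(w)}$ about $w(0)$. This is (H1) with $\alpha=1$ and $N=e^{C''(1+I)}$.

\medskip\noindent
{\it Nondegeneracy.} Let $\{g_j\}$ be an orthonormal basis of the Cameron--Martin space. The conditional measures in hypothesis 1 of Corollary B are nondegenerate Gaussians. Let $T$ be the restriction of $\partial_\omega f_\omega(x)$ to the Cameron--Martin space, so that $TT^*$ is the Malliavin matrix.

Mattingly and Pardoux \cite[Section 3]{MP} proved the following under our assumptions on $\mathcal Z$: for every initial condition $x$, almost surely, $\langle TT^*\varphi,\varphi\rangle>0$ for all nonzero $\varphi\in X$ simultaneously. So $T$ has dense range almost surely, which is hypothesis 2. Corollary B now applies.
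\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{l:crit}]
We first construct stacks. Let $K$ be a block for the $\e_0$-charts, and let $\rho=\rho_0/(2l)$, with $\rho_0$ from Lemma \ref{l:cone}. For $z\in K$ and $z'\in W_{2\rho}(z)$, put $w_k=x'_k-x_k$. Lemma \ref{l:cone} applies at all negative times.

If some $w_{-j}$ were outside the cone, then so would be $w_{-k}$ for all $k\ge j$. This would give $|w_{-k}|_{-k}\ge c'e^{-2\e_0k}$ with $c'>0$, contradicting $|w_{-k}|_{-k}\le2\rho le^{-4\e_0k}$. So all the $w_{-k}$ lie in the cones, and
\begin{equation}\label{eq:app}
\|w_{-k}\|\le le^{-\beta k}\|w_0\|,\qquad\|w_0\|\le|\phi w_0| .
\end{equation}
Call $K$ {\it small} if $x_0$ varies by at most $\rho/l$ on it. By \eqref{eq:app}, on a small block the relation $z'\in W_\rho(z)$ is an equivalence relation. It is closed, so its classes form a measurable partition $\xi_K$, which is a stack by Proposition \ref{p:unst}. On each class $z\mapsto x_0$ is injective, and $\phi$ is bi-Lipschitz on the image. Every set of positive measure contains a small block, so countably many small blocks cover almost all of $Z$.

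If \eqref{eq:null} holds for some $K$, pass to a small block inside it. The atoms of its stack have zero volume, so the SRB property fails.

Conversely, suppose the conditional measures on some stack $\xi$ are not absolutely continuous. Unstable manifolds are second countable, so, after discarding a null set, each of them meets only countably many atoms of any given stack. Hence, for some small block $K$, the conditional measures on $\xi\vee\xi_K$ are not absolutely continuous. Push them to $\R^u$ by $z\mapsto\phi x_0$. Let $B$ be the set of $z$ for which the image of the conditional measure through $z$ has infinite density at $\phi x_0$.

The set $B$ is measurable. By the differentiation theorem for measures, it has positive measure and meets each atom in a set of zero volume. So it meets each unstable manifold in a set of zero volume, and any compact subset of $B$ of positive measure satisfies \eqref{eq:null}.
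\end{proof}

\end{document}
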